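\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{theorem}

\def\ZZ{\mathbb{Z}}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\NN{\mathcal{N}}
\def\TT{\mathcal{T}}
\def\WW{\mathcal{W}}
\def\mm{\mathfrak{m}}
\def\pp{\mathfrak{p}}
\def\ho{\mathbin{\widehat{\otimes}}}
\def\Hom{\mathrm{Hom}}
\def\PGL{\mathrm{PGL}}
\def\Sym{\mathrm{Sym}}
\def\tP{\widetilde{P}}

\title{Torsion Classes Lift to the Extended Bianchi Eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be an imaginary quadratic field in which the prime $p\geq 11$ splits. We show that every non-Eisenstein system of Hecke eigenvalues in the mod $p$ cohomology of $\PGL_2$ over $F$ lifts to a point of the extended eigenvariety of the same tame level. We assume neither ordinarity nor the existence of a classical lift.
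\end{abstract}

\section{Introduction}
Let $F$ be an imaginary quadratic field. The mod $p$ cohomology of a Bianchi group contains Hecke eigenclasses that are not reductions of automorphic forms of the same level and weight. This paper concerns the following question.
\begin{quote}
Is every mod $p$ system of Hecke eigenvalues the reduction of an overconvergent one of finite slope and of the same tame level?
\end{quote}

\noindent The overconvergent eigensystems of finite slope are the points of an eigenvariety \cite{Han17}. Johansson and Newton \cite{JN19} extended it over the boundary of weight space, adding points defined over local fields of characteristic $p$. So the question is whether every residual eigensystem is seen by this space. Over $\mathbb{Q}$ a count of classical forms gives the answer. Over $F$ the Euler characteristics vanish, and there may be no classical forms to count.

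For classes that are nearly ordinary at all primes above $p$, a positive answer follows from Hida theory \cite{Hid94}. Calegari and Mazur \cite{CM09} showed that the resulting families may have only finitely many classical points. In positive slope, Newton's appendix to \cite{Han17} bounds from below the dimension of the eigenvariety at a given point, but it does not produce a point. Classical lifts at higher levels are studied in \cite{CD26}. We know of no earlier general result for non-ordinary torsion classes.

To state our theorem, fix a neat tame level $K^p\subset\PGL_2(\mathbb{A}_F^{p,\infty})$. For a compact open subgroup $K_p$ at $p$, let $Y(K_p)$ be the associated hyperbolic $3$-manifold. Let $\mathbb{T}$ be the algebra generated by the Hecke operators at the good places. A maximal ideal $\mm$ of $\mathbb{T}$ occurring in $H^*(Y(K_p),\FF)$ is \emph{non-Eisenstein} if its Galois representation \cite{Sch15} is absolutely irreducible.

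\begin{theorem}\label{main}
Suppose that $p\geq 11$ splits in $F$ as $\pp_1\pp_2$. Let $\mm$ be a non-Eisenstein maximal ideal occurring in $H^*(Y(K_p),\FF)$ for some $K_p$. Then there is a weight $\kappa$ with values in a local field $E$ such that the overconvergent cohomology of Iwahori level $H^1(Y(I^2),\DD_\kappa)_\mm$ contains an eigenvector for $\mathbb{T}$, $U_{\pp_1}$ and $U_{\pp_2}$ on which both $U_{\pp_i}$ are nonzero. In other words, $\mm$ lifts to a point of the extended eigenvariety of tame level $K^p$.
\end{theorem}

The field $E$ may have characteristic $p$, and we do not prove that it can be taken of characteristic $0$. That stronger statement would imply that the completed homology at $\mm$ is not killed by a power of $p$. This is predicted by Calegari and Emerton \cite{CE12}, but to our knowledge it is open.

We now outline the proof and the contents of the paper. The completed homology $M$ at $\mm$ has projective dimension at most one over the Iwasawa algebra. The main case is that in which $M$ is supersingular at both primes, and there our argument is local. In \S2 we recall the necessary representation theory. Following \cite{GN22} and \cite{Pan22}, we use the work of Pa\v{s}k\=unas to describe $M$ by a module over a regular local ring. If this module is large modulo $p$, a dimension count gives a point of characteristic $p$. Otherwise we write $M=P/xP$, where $P$ is projective and $x$ is an equivariant endomorphism. We must then show that $x$ vanishes somewhere on the extended eigenvariety of $P$.

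Suppose that it does not. Near the boundary of weight space the eigenvariety of $P$ breaks into finite pieces, as in \cite{LWX17}. The norm of $x$ on the first $n$ pieces is a unit on an annulus, and its winding number grows linearly with $n$. If the pieces extended over the whole weight disk, this would force $x$ to have zeros. They do not extend, since they merge near the integral weights, and this is the main difficulty.

In \S3 we locate the disks over which the merging can happen. The ghost theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ2} does not apply to supersingular modules. However, we show that the ghost slopes of an auxiliary module form walls which supersingular slopes cannot cross. In \S4 we bound the valuation of $x$ on the boundaries of small disks and carry the bound to their interiors by the maximum principle. It follows that the winding number is $o(n)$. We treat supersingular modules in \S5 and deduce Theorem \ref{main} in \S6.

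\subsection*{Notations}
Throughout, $p\geq 11$. Let $L/\Qp$ be a finite extension, enlarged when needed, with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. In characteristic $0$ we normalize $v(p)=1$. A \emph{local field} is a finite extension of $L$ or of $\FF((w))$. Analytic curves are Berkovich spaces.

Put $G=\PGL_2(\Qp)$ and $K=\PGL_2(\Zp)$, and let $I\subset K$ be the Iwahori subgroup. Let $r\in\{1,2\}$. An \emph{admissible module} is a finitely generated $\OO[[K^r]]$-module with a compatible action of $G^r$. Its Pontryagin dual $M^\vee$ is a smooth admissible representation. Projectivity and projective dimension refer to $\OO[[K^r]]$. We call $M$ \emph{supersingular} if, for each factor $G$, all irreducible $G$-subquotients of $M^\vee$ are supersingular. For a compact $\OO[[K^r]]$-module $P$ and an irreducible $\FF$-representation $\sigma$ of $K^r$, put $P(\sigma)=\sigma\otimes_{\OO[[K^r]]}P$.

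\section{Representations of $\PGL_2(\Qp)$}
This section collects known results and fixes normalizations.

\subsection{The spaces $S_\kappa(M)$}
A weight is a continuous character $\kappa=(\kappa_i)$ of the torus $(\Zp^\times)^r$ of $I^r$, with values in a Banach--Tate $\OO$-algebra. Let $\DD_\kappa$ be the Banach module of distributions of \cite[\S3]{JN19}, for any allowed radius. For an admissible module $M$ set
\[
S_\kappa(M)=\Hom_{\OO[[I^r]]}(M,\DD_\kappa).
\]
It carries commuting operators $U_1,\dots,U_r$ of norm at most $1$. A \emph{finite slope eigenvector} is a common eigenvector whose eigenvalues are nonzero.

If $M$ is projective, then $S_\kappa(M)$ is a direct summand of a finite sum of copies of $\DD_\kappa$, and $\prod U_i$ is compact. The spectral theory of \cite[\S2]{JN19} then applies. Slope decompositions exist locally on the base and commute with base change. They do not depend on the radius, and in characteristic $0$ they may be computed with locally analytic distributions.

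The weights of $\Zp^\times$ in characteristic $0$ form $p-1$ open unit disks, each with the coordinate $w=\kappa(\exp p)^2-1$. Our convention is that $\Sym^{k-2}$ corresponds to $w_k=\exp(p(k-2))-1$. We call $w$ \emph{integral} if $\log(1+w)/p\in\ZZ$. The \emph{halo} is the region $0<v(w)<1$.

We use the standard consequences of the theta operator and the Atkin--Lehner involution; see \cite[\S\S2--3]{LWX17} and \cite[\S2]{LTXZ2}.

\begin{lemma}\label{AL}
Let $M$ be projective, and suppose that the coordinate of $\kappa_1$ satisfies $\log(1+w)/p=k-2$ with $k\geq2$. Put $\kappa_1'=z^{1-k}\kappa_1$ and $\kappa_1''=z^{k-2}\kappa_1^{-1}$.
\begin{enumerate}
\item[(1)] The $U_1$-slopes in weight $\kappa_1$ consist of the classical ones, which are at most $k-1$, and those of weight $\kappa_1'$ increased by $k-1$.
\item[(2)] If $\kappa_1''\neq\kappa_1$, the classical forms of weights $\kappa_1$ and $\kappa_1''$ are identified. An eigenvalue $\alpha$ corresponds to $\eta p^{k-1}/\alpha$, where $\eta$ is a root of unity depending only on $\kappa_1$. The identification commutes with the endomorphisms of $M$, and with $U_2$ if $r=2$.
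\item[(3)] If $\kappa_1''=\kappa_1$, the eigenvalues on oldforms are paired in the same way, and the newforms have slope $(k-2)/2$.
\end{enumerate}
\end{lemma}
\noindent For $r=2$, ``classical'' refers to the first variable only, and $\kappa_2$ is arbitrary.

\subsection{The modules $\tP$}
By \cite{Pas13}, locally admissible torsion representations of $G$ decompose into blocks, and each supersingular representation forms a block by itself. Hence a supersingular module is a finite direct sum of modules attached to single representations $\pi=\bigotimes_{i=1}^r\pi_i$. Let $\tP_i$ be the projective envelope of $\pi_i^\vee$ in the dual category, and let $R_i$ be its endomorphism ring. Let $\tP$ and $R$ be the completed tensor products over $\OO$ of the $\tP_i$ and of the $R_i$.

\begin{theorem}[Pa\v{s}k\=unas]\label{Pas}
Each $R_i$ is a power series ring in three variables over $\OO$. The functor $N\mapsto N\ho_R\tP$ is an exact equivalence from compact $R$-modules to the dual of the block of $\pi$. The module $\tP$ is projective as a compact $\OO[[K^r]]$-module. Each $\tP_i(\sigma)$ is either zero or a quotient ring of $R_i$ isomorphic to $\FF[[S]]$.
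\end{theorem}
\begin{proof}
See \cite[\S6]{Pas13} and \cite[\S\S5--6]{Pas15}. For the passage to products, see \cite[Appendix B]{GN22} and \cite[\S3]{Pan22}.
\end{proof}

\begin{lemma}\label{cut}
Let $y$ be an endomorphism of a projective compact $\OO[[K^r]]$-module $P$. If $y$ is injective on every $P(\sigma)$, then $y$ is injective and $P/yP$ is projective.
\end{lemma}
\begin{proof}
Modulo the radical, $y$ is an injection of semisimple modules, so it has a left inverse. Lift the left inverse to $y':P\to P$. Then $y'y$ is the identity modulo the radical, hence an automorphism. So $y$ is a split injection.
\end{proof}

Say that a pair $(\kappa_i,\alpha)$, defined over a finite extension of $L$, \emph{occurs} in $M$ if it consists of the $i$-th weight and the $U_i$-eigenvalue of a finite slope eigenvector, for some $i$.

\begin{prop}\label{disjoint}
Let $\kappa$ be a non-integral weight of $\Zp^\times$, and let $v(\alpha)>0$. Then $(\kappa,\alpha)$ cannot occur both in a supersingular module and in an admissible module for $G$ without supersingular subquotients.
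\end{prop}
\begin{proof}
An eigenvector gives a nonzero continuous $G$-map from a locally analytic principal series, which depends only on $(\kappa,\alpha)$, to the unitary Banach representation dual to $M$ \cite{KS12}. Under our hypotheses, the universal unitary completion $\Pi$ of this principal series is admissible and topologically irreducible, by \cite[Proposition 2.5]{Eme05} and \cite{Col10}. So $\Pi$ injects into the dual of $M$, and the reduction of $\Pi$ shares an irreducible subquotient with $M^\vee$. But the reduction of $\Pi$ lies in a single block \cite{Pas13}.
\end{proof}

\section{Walls over the weight space}
Fix a weight disk $\WW$. Let $Q$ be the projective envelope over $\OO[[K]]$ of the self-dual representation $\sigma_0=\Sym^2\otimes\det^{-1}$. The action of $K$ on $Q$ extends to $G$ \cite{HP19}, in more than one way. We need the following form of the ghost theorem.

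\begin{theorem}[Liu--Truong--Xiao--Zhao]\label{ghost}
The slopes $s_1(w)\leq s_2(w)\leq\cdots$ of $U_1$ on $S_w(Q)$, for $w\in\WW$, do not depend on the extension of the action to $G$. They have the following properties.
\begin{enumerate}
\item[(1)] On the halo, $s_n(w)=\lambda_nv(w)$. The $\lambda_n$ increase strictly, and $\lambda_n=\gamma n+O(1)$ with $\gamma>0$.
\item[(2)] The number $d_k^{\rm Iw}$ of classical eigenvalues at $w_k$ satisfies $d^{\rm Iw}_{k+p-1}=d^{\rm Iw}_k+2$.
\item[(3)] For $n\geq2$, the locus where $s_{n-1}<s_n<s_{n+1}$ is the complement of finitely many closed disks. There are a constant $C_0$ and a coordinate $\xi$ identifying $\{v(w)\geq1\}$ with the closed unit disk, both independent of $n$, such that this locus contains
\[
\Omega_n=\WW\setminus\bigcup_{\substack{c\in\ZZ\\ n/2\leq c\leq C_0n}}H_{n,c},
\qquad H_{n,c}=\bigl\{v(\xi-c)\geq|n-c-\tfrac12|\bigr\}.
\]
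\end{enumerate}
\end{theorem}
\begin{proof}
The forms of \cite{LTXZ2} take values in functions. Ours are dual to their forms for the module $\Hom_{\OO[[K]]}(Q,\OO[[K]])$, which is again a projective envelope of $\sigma_0$ with an action of $G$. The local ghost theorem of \cite{LTXZ2}, with $a=2$, therefore identifies the $s_n$ with the slopes of the ghost series. Parts (1) and (2) are in \cite[\S4]{LTXZ1}.

For (3), the zeros of the ghost series are among the $w_k$ with $k=k_0+(p-1)c$, where $k_0$ is fixed and $c=d_k^{\rm Iw}/2$. By \cite[Theorem 5.19]{LTXZ1}, $n$ fails to be a vertex of the Newton polygon exactly when, for some such $k$,
\[
\ell:=|n-c|+1\leq d_k^{\rm new}/2
\quad\text{and}\quad
v(w-w_k)\geq\Delta_{k,\ell}-\Delta_{k,\ell-1}.
\]
The estimates of \cite[\S5]{LTXZ1} give $\Delta_{k,\ell}-\Delta_{k,\ell-1}\geq\ell+\frac12$. Moreover $d_k^{\rm new}/2=c-d_k^{\rm ur}$, with $0\leq d_k^{\rm ur}=2c/(p+1)+O(1)$. Take
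\[
\xi=\bigl(\log(1+w)/p+2-k_0\bigr)/(p-1),
\]
so that $v(w-w_k)=1+v(\xi-c)$. Now apply the criterion to $n-1$ and $n$.
\end{proof}

We call the $H_{n,c}$ the \emph{holes} of $\Omega_n$. For each action of $G$ on $Q$, the $n$-th eigenvalue is an analytic function on $\Omega_n$. We now vary its leading term.

\begin{lemma}\label{residue}
There are an integer $n_0\geq3$ and admissible modules $Q_u$ for $u\in\overline{\FF}_p^\times$, each equal to $Q$ as a $K$-module after extending scalars, with the following properties. No $Q_u$ has a supersingular subquotient. For $n\in n_0+2\ZZ_{\geq0}$, the $n$-th eigenvalue $\alpha_{n,u}$ of $Q_u$ is such that $\alpha_{n,u}/\alpha_{n,1}$ has constant reduction $u$ on $\Omega_n$.
\end{lemma}
\begin{proof}
The pro-$p$ Iwahori invariants of $(Q/\varpi)^\vee$ have a basis $e,e'$ of $I$-eigenvectors with distinct characters, where $e$ lies in the $K$-socle $\sigma_0$. Accordingly $Q|_I$ is a sum of two indecomposable projective modules.

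The group $G$ is the amalgam over $I$ of $K$ and $\langle I,\tau\rangle$, where $\tau=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. Start from one action of $G$, and conjugate the action of $\tau$ by a scalar on one of the two summands. This gives new actions of $G$ in which $\tau e$ is any prescribed nonzero multiple of $e'$.

Since the $K$-socle is $\sigma_0$, the vector $e'$ generates a full principal series of $\PGL_2(\FF_p)$. Hence $U_1e$ is a nonzero multiple of $e$, and it is rescaled together with $\tau e$. On the other hand $U_1e'$ lies in $\sigma_0$ and has the character of $e'$, so $U_1e'=0$. Choose $Q_u$ such that $U_1e=u^{-1}e$. It is indecomposable and not supersingular, so it has no supersingular subquotient. Unit eigenvalues occur over exactly one disk $\WW_{\rm ord}$. Over that disk there is one of them, and it reduces to $u^{-1}$.

Let $\kappa\in\WW$ have coordinate $w_k$ with $k>2$. For $k$ in one class modulo $p-1$ we have $\kappa''\in\WW_{\rm ord}$. Then $\kappa'\notin\WW_{\rm ord}$. Indeed $\kappa'\kappa''=z^{-1}$, whereas the weights in $\WW_{\rm ord}$ restrict to $z^{\pm1}$ on $\mu_{p-1}$. By Lemma \ref{AL}, the slope $k-1$ occurs exactly once at $w_k$, in position $n=d_k^{\rm Iw}$. For this $n$, the ratio $\alpha_{n,u}/\alpha_{n,1}$ reduces to $u$ at $w_k$. These positions form an arithmetic progression of difference $2$.

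The ratio has absolute value $1$ on the connected open set of Theorem \ref{ghost}(3). Its image misses the Gauss point, because nonconstant analytic functions are open maps. So the image lies in a single residue disk.
\end{proof}

Put $\NN=\{0\}\cup(n_0+2\ZZ_{\geq0})$, with $\Omega_0=\WW$ and $s_0=\lambda_0=0$.

\begin{prop}\label{wall}
Let $n\in\NN$ be nonzero. Let $Z$ be an analytic curve without boundary over $L$, with a map $w:Z\to\Omega_n$ and a unit $\alpha\in\OO(Z)^\times$. Suppose that $(w(z),\alpha(z))$ occurs in a supersingular module for every rigid point $z$. Suppose also that $w$ is not an integral constant on any irreducible component. Then the sign of $v(\alpha)-s_n(w)$, which may be $+$, $-$ or $0$, is locally constant on $Z$.
\end{prop}
\begin{proof}
We may assume that $Z$ is smooth and connected. Put $\beta=\alpha/\alpha_{n,1}(w)$. If the assertion fails, there is a point $z$ of type 2 at which $|\beta|=1$ and the reduction $\widetilde\beta$ is a nonconstant function on the residue curve. Over $\mathbb{C}_p$, all but finitely many directions at $z$ correspond to open disks in $Z$. Hence for all but finitely many $u$ there is such a disk at which $\widetilde\beta$ takes the value $u$. By Lemma \ref{residue}, the function $\beta-\alpha_{n,u}/\alpha_{n,1}$ reduces to $\widetilde\beta-u$. So it has a zero $z_u$ in that disk.

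The integral weights have compact closure in each closed subdisk of $\WW(\mathbb{C}_p)$. If $w$ is nonconstant, they therefore lie in only finitely many directions at $w(z)$. In all cases $w(z_u)$ is non-integral for all but finitely many $u$. The pair $(w(z_u),\alpha(z_u))$ has positive slope, and it occurs both in $Q_u$ and in a supersingular module. This contradicts Proposition \ref{disjoint}.
\end{proof}

We apply this to the eigenvariety of a projective supersingular module over a connected curve. There the locus $v(\alpha)<s_n(w)$ is open and closed. When conditions of this kind bound all the $U_i$-slopes, the corresponding locus is finite over the base. The associated generalized eigenspaces then form a vector bundle.

\section{The boundary vs.\ the center of a weight disk}
The goal of this section is Proposition \ref{flux}, which uses only the shape of the sets $\Omega_n$. Suppose that we are given, for each $n\in\NN$, a vector bundle $\EE_n$ on $\Omega_n$ with an automorphism $x$ whose eigenvalues have valuation $\geq0$. Assume that $\EE_0=0$. For $m<n$, assume that $\EE_m$ is an $x$-stable direct summand of $\EE_n$ on $\Omega_m\cap\Omega_n$, compatibly in $m$ and $n$. Put
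\[
f_n=v\bigl(\det(x\,|\,\EE_n)\bigr).
\]
The determinant is a unit, so on the halo $f_n=\mu_n+e_nv(w)$ with $e_n\in\ZZ$.

\begin{prop}\label{flux}
Suppose that the rank of $\EE_n$, $\mu_n$ and $e_n$ change by a bounded amount between consecutive elements of $\NN$. Then $e_n=o(n)$.
\end{prop}

Let $\TT$ be the tree whose points are the disks $\{v(\xi-c)\geq t\}$ with $c\in\ZZ$ and $t\geq0$. We call $t$ the \emph{depth}. The vertices are the points of integral depth, and the boundary points of the holes are midpoints of edges. Slopes on $\TT$ are measured in the direction of increasing depth.

On $\TT\cap\Omega_n$ the function $f_n$ is linear on edges, with integer slopes. It is constant on every disk contained in $\Omega_n$. At a vertex, the incoming slope is the sum of the $p$ outgoing slopes; at the root, the incoming slope is $e_n$. For $m<n$ we have $f_n-f_m\geq0$ wherever both functions are defined.

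Call $n\in\NN$ \emph{good} at $\zeta\in\TT$ if $\zeta\in\Omega_n$. It is then good on the whole segment from the root to $\zeta$. Below, $d$ is a sufficiently large integer. The constants depend only on $\WW$ and on the bound assumed in Proposition \ref{flux}.

\begin{lemma}\label{gap}
If $\zeta\in\TT$ has depth at most $d$, then consecutive good indices at $\zeta$ differ by at most $20d$, and there are infinitely many of them.
\end{lemma}
\begin{proof}
Suppose that $\zeta\in H_{n,c}$, and write $|n-c-\frac12|=j-\frac12$. Then $1\leq j\leq d$, and $\zeta$ determines $c$ modulo $p^j$. So $n$ lies in one of two classes modulo $p^j$. Among $8d$ consecutive integers $\geq n_0$, this excludes at most
\[
\sum_{j=1}^d2(8d/p^j+1)\leq 16d/(p-1)+2d<4d.
\]
But $4d$ of these integers lie in $\NN$.
\end{proof}

\begin{lemma}\label{growth}
There is a constant $C$ with the following property. If $\zeta\in\TT$ has depth at most $d$, and $m<m'\leq m+20d$ are good at $\zeta$, then
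\[
f_{m'}(\zeta)-f_m(\zeta)\leq B(d):=\exp(C\log^2d).
\]
\end{lemma}
\begin{proof}
Put $g=f_{m'}-f_m\geq0$. In this proof, holes are those of $\Omega_m$ and $\Omega_{m'}$. Let $\zeta_0,\zeta_1,\dots$ be the vertices on the segment from the root to $\zeta$. Let $g_j=g(\zeta_j)$, and let $\sigma_j$ be the slope of $g$ leaving $\zeta_j$ along this segment. Put $\sigma_{-1}=e_{m'}-e_m$. By hypothesis, $g_0$ and $\sigma_{-1}$ are $O(d)$.

Suppose that another edge leaving $\zeta_j$ has slope $-s<0$. Since slopes are integers and are conserved at vertices, we can draw $s$ descending paths, starting with that edge and ending at boundaries of holes, such that an edge used by $t$ paths has slope at most $-t$. If $t_H$ paths end at a hole $H$ of depth $\theta_H$, the positivity of $g$ gives $t_H(\theta_H-j)\leq g_j$. In particular $t_H=0$ if $\theta_H-j>g_j$. Therefore
\begin{equation}\label{rec}
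\sigma_j\leq\sigma_{j-1}+a_jg_j,\qquad a_j=\sum_H\frac1{\theta_H-j}.
\end{equation}
Here $H$ runs over the holes that branch off the segment at $\zeta_j$ and satisfy $\frac12\leq\theta_H-j\leq g_j$.

We estimate $a_j$ under the assumption $g_j\leq \exp(d)$. The centers $c$ of these holes lie in one class modulo $p^j$, and $\theta_H$ equals $|m-c-\frac12|$ or $|m'-c-\frac12|$. So the holes with $\theta_H\geq d^3$ contribute $O(d^{-3}+dp^{-j})$. There are $O(d^3)$ other holes, and each contributes at most $2$.

Let $j_0=\lceil\log_p(3d^3)\rceil$. The holes with $\theta_H<d^3$ have centers in two intervals of length $2d^3$, so at most two of them branch off at a depth $\geq j_0$. Thus $a_j=O(d^3)$ for all $j$, and $a_j=O(d^{-2})$ with at most $j_0+2$ exceptions.

Set $\Phi_j=g_j+d\max(\sigma_{j-1},0)$. From \eqref{rec} and $g_{j+1}=g_j+\sigma_j$ we get
\[
\Phi_{j+1}\leq(1+d^{-1}+2da_j)\Phi_j.
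\]
As $\Phi_0=O(d^2)$ and there are at most $d$ steps, we obtain $\Phi_j\leq\exp(C\log^2d)$. For large $d$ this is less than $\exp(d)$, so the assumption on $g_j$ holds by induction. The same inequality covers the last, possibly partial, edge.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flux}]
Let $n\in\NN$ be large. Put $d=\lceil2\log_pn\rceil$ and $B=B(d)$, so that $B=n^{o(1)}$. For a vertex $\zeta$ of depth $d$ and an index $m$ good at $\zeta$, let $\phi_m(\zeta)$ be the incoming slope of $f_m$ at $\zeta$.

\smallskip
\emph{Step 1: the disks of depth $d$.} Let $\Delta$ be the closed disk with boundary point $\zeta$. If $\Delta$ contains no integer of $[1,C_0n]$, then $\phi_m(\zeta)=0$ for all good $m\leq n$. Otherwise it contains exactly one such integer $c$. Let $m^*$ be the least good index greater than $2c$; by Lemma \ref{gap}, $m^*=O(n)$. For good $m\leq\max(n,m^*)$ we have $C_0m<p^d$. So the only hole of $\Omega_m$ that can meet $\Delta$ is $H_{m,c}$, and there is none if $m=0$ or $m>2c$. In these two cases $\phi_m(\zeta)=0$. In particular, $\EE_{m^*}$ is defined on all of $\Delta$.

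By Lemmas \ref{gap} and \ref{growth}, every eigenvalue of $x$ on $\EE_{m^*}$ at $\zeta$ has valuation at most $B$. Apply the maximum principle to the coefficients of the characteristic polynomial of $x^{-1}$. It shows that the same bound holds at every point of $\Delta$.

Now let $m<m'\leq m^*$ be consecutive good indices at $\zeta$, and put $g=f_{m'}-f_m$. The bundle $\EE_{m'}/\EE_m$ has rank $O(d)$. Hence $0\leq g\leq O(dB)$ wherever $g$ is defined on $\Delta$. On the path from $\zeta$ towards $c$, the function $g$ has constant integer slope $\phi_{m'}(\zeta)-\phi_m(\zeta)$ until the path enters a hole. Consequently there is $J=O(dB)$ such that this slope is zero whenever $|m-c|$ and $|m'-c|$ both exceed $J$. In any case its absolute value is at most $B$, because $0\leq g\leq B$ on the edge arriving at $\zeta$.

We sum these differences, starting from $0$ or from $m^*$. For every good $m\leq n$ this gives
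\[
\phi_m(\zeta)=0\ \text{ if }|m-c|>J,\qquad \phi_m(\zeta)=O(JB)\ \text{ in all cases.}
\]

\emph{Step 2: the tree up to depth $d$.} For $\zeta\in\TT$ of depth at most $d$, let $m(\zeta)$ be the largest index $\leq n$ that is good at $\zeta$. Then $n-20d\leq m(\zeta)\leq n$, and $m(\zeta)=n$ at the root. The function $m(\cdot)$ can jump only at the boundary of a hole $H_{m,c}$ of depth at most $d$ with $n-20d\leq m\leq n$. There are $O(d^2)$ such points, and all are midpoints of edges.

Consider the slope of $f_{m(\zeta)}$ at $\zeta$. It is conserved at vertices. Where $m(\cdot)$ drops from $m'$ to $m$, it changes by the slope of $f_{m'}-f_m$ on the preceding half edge. By Lemma \ref{growth} this change is at most $2B$ in absolute value. Hence
\[
e_n=\sum_{\zeta\text{ of depth }d}\phi_{m(\zeta)}(\zeta)+O(d^2B).
\]
By Step 1, a vertex contributes only if its disk contains an integer $c$ with $|n-c|\leq J+20d$. We conclude that $e_n=O((J+d)JB+d^2B)=n^{o(1)}$.
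\end{proof}

\section{Finite slope eigenvectors of supersingular modules}
In this section we prove the local form of our result.

\begin{theorem}\label{local}
Let $M$ be a nonzero supersingular module of projective dimension at most one. Then $S_\kappa(M)$ contains a finite slope eigenvector for some weight $\kappa$ with values in a local field.
\end{theorem}

We may assume that $M=N\otimes_R\tP$ as in Theorem \ref{Pas}. Each $M(\sigma)=N\otimes_R\tP(\sigma)$ is finite, and in particular $N$ is finitely generated.

\begin{lemma}\label{depth}
Either $\dim N/\varpi N\geq2r$, or $N$ is $\OO$-flat and Cohen--Macaulay of dimension $2r$.
\end{lemma}
\begin{proof}
Tensoring a free resolution of $N$ with $\tP$ gives a projective resolution of $M$. So $\mathrm{Tor}^R_i(N,\tP(\sigma))=0$ for $i\geq2$. A nonzero $\tP(\sigma)$ is the quotient of $R$ by a regular sequence of length $2r+1$. The depth sensitivity of the Koszul complex gives $\operatorname{depth}N\geq2r$. If $\dim N/\varpi N<2r$, then $N$ is Cohen--Macaulay of dimension $2r$, and $\varpi$ is part of a system of parameters for it.
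\end{proof}

\subsection{The case $\dim N/\varpi N\geq 2r$}
We first show that part of the finite slope locus in characteristic $p$ is algebraic. As in \cite[\S2]{DL16}, the map to the deformation space extends because the elements of $R$ give bounded functions.

\begin{prop}\label{alg}
Let $r=1$. There are a complete local domain $A$ of dimension $2$ and a surjection $(R/\varpi)[[w]]\to A$ with the following properties.
\begin{enumerate}
\item[(1)] An element of $R$ that kills every $\tP(\sigma)$ is nilpotent in $A/wA$.
\item[(2)] Let $y:A\to E$ be a continuous map to a local field with $y(w)\neq0$. After enlarging $E$, there are a weight $\kappa$ over $E$ and a nonzero continuous $I$-map $\tP\to\DD_\kappa$ on which $R$ acts through $y$ and $U_1$ acts by a nonzero scalar.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $a$ in the maximal ideal of $R$ that is injective on every $\tP(\sigma)$. By Lemma \ref{cut} and Nakayama's lemma, $\tP$ is finitely generated and projective over $\OO[[a]][[K]]$. We may thus regard it as a family of projective supersingular modules with parameter $a$.

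A nonzero projective module has classical forms in large weight. So we can choose a disk $\WW$ and $n\in\NN$ such that, at some point $(a,w)$ with $w$ in the halo, the number $\nu$ of slopes less than $\lambda_nv(w)$ is positive. Apply Proposition \ref{wall} along the lines with $a$ fixed and along those with $w$ fixed and non-integral. It shows that $\nu$ does not depend on the point.

Let $\mathbb{D}$ be the open unit disk over $\FF((w))$ with coordinate $a$, equipped with the characteristic $p$ weight of $\WW$. Normalize valuations so that $w$ has valuation $1$. In the analytic adic space with coordinates $(a,w)$, a bounded part of the Newton polygon is constant near any rigid point of $\mathbb{D}$. Every neighborhood of such a point meets the halo. Hence exactly $\nu$ eigenvalues satisfy $|\alpha|>|w|^{\lambda_n}$ at each rigid point of $\mathbb{D}$, and they define a vector bundle on $\mathbb{D}$.

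Let $\mathcal{C}$ be a reduced irreducible component of the finite cover of $\mathbb{D}$ defined by the action of $R$ and $U_1$ on this bundle. Let $A$ be the image of $(R/\varpi)[[w]]$ in $\OO(\mathcal{C})$. The functions on $\mathbb{D}$ bounded by $1$ form the ring $\FF[[a,w]]$. So every function on $\mathcal{C}$ bounded by $1$ is integral over this ring, and $A$ is a finite extension domain of it. The rigid generic fiber of $A$ over $\FF((w))$ is irreducible \cite[Theorem 2.3.1]{Con99}. Therefore $\mathcal{C}$ surjects onto it, which proves (2).

For (1), let $\varphi$ be an eigenvector at a point of $\mathcal{C}$, and let $\|\varphi\|$ be its supremum norm. We have
\[
\varphi(t)=\alpha^{-1}\sum_j\gamma_j\varphi(\gamma_j^{-1}t),
\]
where the coset representatives $\gamma_j$ for $U_1$ act on $\DD_\kappa$ by compact operators defined over $\FF((w))$. Since $|\alpha|>|w|^{\lambda_n}$, there is a finite-dimensional subspace $V$ of $\DD_\kappa$, independent of the point, such that all values of $\varphi$ lie within $|w|\|\varphi\|$ of the scalar extension of $V$.

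Choose an open subgroup $K'\subset I$ with $\|(k-1)t\|\leq|w|\|t\|$ for $k\in K'$ and $t\in V$. Then $\|\varphi\circ(k-1)\|\leq|w|\|\varphi\|$ for $k\in K'$. If $h\in R$ kills all the $\tP(\sigma)$, then some power $h^m$ kills the $K'$-coinvariants of $\tP/\varpi$. Hence $|h|^m\leq|w|$ on $\mathcal{C}$. So $h^m/w$ is integral over $\FF[[a,w]]$, and $h$ is nilpotent in $A/wA$.
\end{proof}

\begin{prop}\label{charp}
Theorem \ref{local} holds if $\dim N/\varpi N\geq2r$.
\end{prop}
\begin{proof}
Let $A_i$ be the ring of Proposition \ref{alg} for $\pi_i$, with variable $w_i$. Let $A$ be the completed tensor product of the $A_i$ over $\FF$. Let $T$ be the quotient of $R/\varpi$ acting faithfully on $N/\varpi N$, and put $A'=A\otimes_RT$. This is the quotient of $A\ho_\FF T$ by $3r$ elements, so
\[
\dim A'\geq2r+2r-3r=r.
\]
All the $N\otimes_R\tP(\sigma)$ are finite. By Proposition \ref{alg}(1), the maximal ideal of $R$ is therefore nilpotent in $A'/(w_1,\dots,w_r)$, and this ring is finite. So $A'$ is finite over $\FF[[w_1,\dots,w_r]]$, and it contains this ring because its dimension is at least $r$.

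Thus there is a continuous map $y$ from $A'$ to a local field $E$ that sends all the $w_i$ to the same nonz
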